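\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\pE}{\widetilde{\mathbf{E}}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\He}{\operatorname{He}}
\newcommand{\Id}{\mathrm{Ideal}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Robust Mean and Covariance Estimation at Every\\ Sample Size by Convex Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper concerns the estimation of the mean and covariance of an unknown subgaussian distribution on $\R^d$ from $n$ samples, a fraction $\eta$ of which have been replaced by an adversary. We ask how accurate a polynomial-time estimate can be, as a function of $n$, $d$ and $\eta$.

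We treat the sample as a corrupted codeword and decode it with one convex program. For each fixed $t\ge1$, if $n\ge\max(d,d^{t-1})$ and $n^{-1/2}\le\eta\le1/10$, the mean is recovered to within $O(\sqrt{d/n}+\eta R_t)$ and the covariance to within $O(\sqrt{d/n}+\eta R_t^2)$, where
\[
R_t=\eta^{-1/(2t)}\left(1+\frac{d^t\,\mathrm{polylog}\,n}{n}\right)^{1/(4t)}.
\]
The method of certified moments has $1/(2t)$ in place of the last exponent. For every $n\ge d$ polynomial in $d$, we prove a lower bound against low-degree tests which matches the best of our rates up to logarithmic factors. The case $t=2$ also gives a polynomial-time certificate for the sparse singular values of a random matrix at the threshold $n\approx\eta^2d^2$, where only a quasi-polynomial algorithm was known.
\end{abstract}

\section{Introduction}

This paper is about estimation from contaminated data. We would like to learn a vector $x\in\R^d$ from the observations
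\begin{equation}\label{eq:model}
y_i=x+e_i+z_i,\qquad 1\le i\le n.
\end{equation}
The small errors $z_i$ are i.i.d.\ and $\sigma$-subgaussian, meaning that $\E e^{\ip{z_i}{\theta}}\le e^{\sigma^2\|\theta\|^2/2}$ for all $\theta\in\R^d$. Their distribution is otherwise unknown, and we would like to learn their covariance $\Sigma$ as well. At most $k=\eta n$ of the gross errors $e_i$ are nonzero. Their positions and values are chosen by an adversary who has seen $x$ and all the $z_i$. Throughout, $\|\cdot\|$ is the Euclidean norm of a vector and the operator norm of a matrix.

If there were no gross errors, we would use the sample mean and covariance,
\begin{equation}\label{eq:ideal}
x^{\Id}=x+\bar z,\qquad \Sigma^{\Id}=\frac1n\sum_i(z_i-\bar z)(z_i-\bar z)^*,\qquad \bar z=\frac1n\sum_iz_i.
\end{equation}
For $\sigma=1$ and $n\ge d$, both have error $O(\sqrt{d/n})$. Given unlimited computing time, gross errors add only $O(\eta\sqrt{\log(1/\eta)})$ to the error on the mean \cite{SCV}. The polynomial-time methods that grew out of \cite{DKKLMS,LRV} pay more. With about $d$ samples they add $O(\sqrt\eta)$ \cite{DKKLMS2,SCV}. With enough samples to certify a bound on the empirical moments of order $2t$, they add $O(\eta^{1-1/(2t)})$ \cite{HL,KSS}, and such certificates exist for every subgaussian distribution \cite{DHPT1}.

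Empirical moments are wasteful when $n<d^t$. For Gaussian $z_i$, the average of $\ip{z_i}{v}^{2t}$ is at least of order $1+d^t/n$ in the direction $v=z_1/\|z_1\|$. The best error bound that follows from this moment and H\"older's inequality is therefore
\begin{equation}\label{eq:old}
\eta^{1-1/(2t)}\,(1+d^t/n)^{1/(2t)}.
\end{equation}
Diakonikolas, Hopkins, Pensia and Tiegel \cite{DHPT2} improved on this for $t=2$. By certifying sparse singular values instead of moments, they beat $\sqrt\eta$ with about $\eta^2d^{2+\epsilon}+d^{1+\epsilon}$ samples, where \eqref{eq:old} needs $\eta d^2$. Their work leaves two gaps. The running time is $n^{O(1/\epsilon)}$, so reaching the threshold $\eta^2d^2$ suggested by \cite{MW} takes quasi-polynomial time. Also, the value they certify does not give an error below $\eta^{3/4}$ for any $n$, and they leave undetermined the smallest value that can be certified efficiently.

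We close both gaps. For every $t$, we halve the last exponent in \eqref{eq:old} with a program whose degree depends on $t$ alone. Up to logarithms, and for $n\ge d^{t-1}$, order $t$ then overtakes order $t-1$ at $n\approx\eta^{2/(t-1)}d^t$ rather than at $n\approx\eta^{1/(t-1)}d^t$. We also show that low-degree tests can do no better at any polynomial sample size.

Our estimator follows the scheme that Cand\`es and Randall \cite{CR} proposed for decoding real codes with both gross and small errors. They remove the signal with a parity check and minimize an $\ell_1$ measure of the gross errors, subject to a norm constraint which the small errors are known to satisfy. They then apply the ideal estimator to the corrected data. The resulting error is the ideal error plus a multiple of the radius of the constraint. Now \eqref{eq:model} is their model for the repetition code with symbols in $\R^d$. We show that the scheme carries over, so that the whole problem becomes that of finding a computable norm in which the small errors are as small as possible.

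Section \ref{sec:mean} treats the mean and Section \ref{sec:cov} the covariance. The lower bound is stated in Section \ref{sec:lower}, and the proofs are in Section \ref{sec:proofs}.

\section{Estimating the Mean by Convex Programming}\label{sec:mean}

We fix an integer $t\ge1$ and assume from now on that
\begin{equation}\label{eq:standing}
d\ge2,\qquad n\ge\max(d,d^{t-1}),\qquad \sqrt n\le k\le n/10 .
\end{equation}
Our rates are expressed through
\begin{equation}\label{eq:R}
R_t(\Lambda)=\eta^{-1/(2t)}\left(1+\Lambda\,d^t/n\right)^{1/(4t)},\qquad\eta=k/n .
\end{equation}
Little is lost by taking $k\ge\sqrt n$. The integer $k$ is only an upper bound on the number of gross errors, and when $k\approx\sqrt n$ and $d^{t-1}\le n\le d^t$, our rates already equal $\sqrt{d/n}$ up to logarithms.

For $Z\in\R^{n\times d}$ with rows $z_i$, the \emph{sparse singular value} is
\[
b_k(Z)=\max_{|I|\le k,\ \|v\|=1}\Big(\sum_{i\in I}\ip{z_i}{v}^2\Big)^{1/2}.
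\]
This is the norm we would like to constrain. No efficient way of computing it is known, so we use a semidefinite relaxation.

\begin{definition}\label{def:N}
Let $\mathcal X$ be the set of triples $(w,u,v)\in\{0,1\}^n\times\R^n\times\R^d$ with $\sum_iw_i=k$ and $\|u\|=\|v\|=1$. A \emph{pseudo-expectation} is a linear functional $\pE$ on the polynomial functions of degree at most $4t$ on $\mathcal X$, such that $\pE1=1$ and $\pE f^2\ge0$ whenever $\deg f\le2t$. Set
\[
N(Z)=\max_{\pE}\ \pE\sum_iw_iu_i\ip{z_i}{v}.
\]
\end{definition}

Evaluation at a point of $\mathcal X$ is a pseudo-expectation. Moreover, $\mathcal X$ is preserved by sign changes of the $u_i$, permutations of the indices $i$, and orthogonal maps of $v$. Hence $N$ is a norm, and by convexity
\begin{equation}\label{eq:props}
b_k(Z)\le N(Z),\qquad N(D\Pi ZB)\le N(Z)
\end{equation}
for every permutation matrix $\Pi$, every diagonal $D$ with $\|D\|\le1$, and every $B\in\R^{d\times d}$ with $\|B\|\le1$.

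The parity checks of the repetition code are the differences $y_i-y_j$, which do not involve $x$. We attach to each sample a number $s_i\in[0,1]$, a relaxed indicator of a gross error. Reading indices modulo $n$, let $H_\tau(s)$ be the matrix whose $i$th row is
\[
(1-s_i-s_{i+\tau})_+\,(y_i-y_{i+\tau}).
\]
The decoder solves
\begin{equation}\label{eq:P}
(P)\qquad\min_{s\in[0,1]^n}\|s\|_{\ell_1}\quad\text{subject to}\quad N(H_\tau(s))\le2\lambda,\quad1\le\tau<n.
\end{equation}
From a solution $\hat s$ it keeps the samples in $K=\{i:\hat s_i\le1/4\}$, and returns
\begin{equation}\label{eq:est}
\hat x=\frac1{|K|}\sum_{i\in K}y_i,\qquad\hat\Sigma=\frac1{|K|}\sum_{i\in K}(y_i-\hat x)(y_i-\hat x)^*.
\end{equation}

The program is convex: by \eqref{eq:props}, $N(H_\tau(s))$ is a convex nondecreasing function of the row weights, and these are convex in $s$. It can also be solved in time polynomial in $n^t$ and the input length. The linear relations among monomials on $\mathcal X$ form the kernel of their Gram matrix under the uniform measure, which is explicit and rational. Thus $N(Z)$ is the value of a semidefinite program of size $n^{O(t)}$, for which the uniform measure is strictly feasible. Its feasible set is bounded: one minus the square of any coordinate is a sum of squares on $\mathcal X$, so every monomial has pseudo-expectation in $[-1,1]$. The ellipsoid method \cite{GLS} therefore evaluates $N$, and then solves $(P)$, whose feasible set contains $[1/2,1]^n$. Approximate solutions suffice, since the proofs use the optimal value only to within $1/4$ and the constraints only to within a constant factor.

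Our first result makes no probabilistic assumption.

\begin{theorem}\label{teo:mean}
Suppose that there are at most $k$ gross errors and that the small errors obey $N(Z)\le\lambda$. Then
\begin{equation}\label{eq:mean}
\|\hat x-x\|\le27\,\frac{\sqrt k\,\lambda}{n}+\|x^{\Id}-x\| .
\end{equation}
\end{theorem}

Everything now depends on how small we may take $\lambda$. The answer is the main result of the paper.

\begin{theorem}\label{teo:noise}
There is a constant $C_t$ such that the following holds with $R_t=R_t((\log n)^{C_t})$. If the rows of $Z$ are independent and $\sigma$-subgaussian, then
\begin{equation}\label{eq:lambda}
N(Z)\le\lambda:=C_t\,\sigma\sqrt{d+kR_t^2}
\end{equation}
with probability at least $1-2e^{-d}$.
\end{theorem}

Since $N(Z)\ge b_k(Z)$ for every matrix, computing $N(Z)$ certifies a bound on the sparse singular value. For $t=2$ and $\sigma=1$, the certified bound is
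\begin{equation}\label{eq:ssv}
\frac{b_k(Z)^2}{n}\le C\left[\frac dn+\sqrt\eta+\Big(\frac{\eta^2d^2\log^Cn}{n}\Big)^{1/4}\right].
\end{equation}
This tends to zero when $\eta\to0$ and $n\gg d+\eta^2d^2\log^Cn$. A relaxation of degree $8$ thus reaches the threshold for which \cite{DHPT2} needs time $n^{O(\log d)}$.

From here on, $R_t$ and $\lambda$ are as in Theorem \ref{teo:noise} whenever the small errors are random.

\begin{corollary}\label{cor:mean}
In the model \eqref{eq:model}, with probability $1-O(e^{-d})$ and for every choice of at most $k$ gross errors,
\[
\|\hat x-x\|\le C'_t\,\sigma\left(\sqrt{d/n}+\eta R_t\right).
\]
\end{corollary}

Suppose for example that $d^2\le n\le d^3$. The choice $t=2$ gives an additional error $\eta^{3/4}$. Ignoring logarithms, the choice $t=3$ gives $\eta^{5/6}(d^3/n)^{1/12}$, which is better once $n\gg\eta d^3$. The bound \eqref{eq:old} is better only once $n\gg\sqrt\eta\,d^3$.

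\section{Estimating the Covariance by Convex Programming}\label{sec:cov}

The samples kept by $(P)$ also have nearly the right second moments.

\begin{theorem}\label{teo:cov}
Under the hypotheses of Theorem \ref{teo:mean},
\begin{equation}\label{eq:cov}
\|\hat\Sigma-\Sigma\|\le224\,\frac{\lambda^2}{n}+\|\Sigma^{\Id}-\Sigma\| .
\end{equation}
\end{theorem}

When $\Sigma$ is ill conditioned, one usually wants an error that is small relative to $\Sigma$ in every direction. This is obtained by whitening the same data repeatedly.

\begin{corollary}\label{cor:cov}
Put $\varepsilon=C'_t\,\sigma^2(\sqrt{d/n}+\eta R_t^2)$ for a suitable constant $C'_t$. Each of the following holds with probability $1-O(e^{-d})$, for every choice of at most $k$ gross errors.
\begin{enumerate}
\item In the model \eqref{eq:model}, $\|\hat\Sigma-\Sigma\|\le\varepsilon$.
\item Suppose instead that $\Sigma^{-1/2}z_i$ is $\sigma$-subgaussian, that $I\preceq\Sigma\preceq\kappa I$ for a known $\kappa$, and that $\varepsilon\le1/4$. Then $1+\lceil\log_2\kappa\rceil$ calls to $(P)$ produce an estimate with
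\[
(1-3\varepsilon)\Sigma\preceq\hat\Sigma\preceq(1+3\varepsilon)\Sigma .
\]
\end{enumerate}
\end{corollary}

Take $t=2$, $\sigma=O(1)$ and $\eta$ below a small constant. Then $O(d+\eta^2d^2\,\mathrm{polylog}\,d)$ samples give $\Sigma$ to within ten percent in every direction, in time polynomial in the input length and $\log\kappa$. The corresponding result of \cite{DHPT2} uses $\widetilde O(d^{1+\epsilon}+\eta^2d^{2+2\epsilon})$ samples and time $n^{O(1/\epsilon)}$, although it needs no bound $\kappa$.

\section{Lower Bounds}\label{sec:lower}

The terms $\eta R_t$ and $\eta R_t^2$ are not statistically necessary, so a matching lower bound has to restrict the computation. We use the low-degree framework \cite{KWB}, as do \cite{MW,DHPT2}. Fix an integer $s\ge1$, suppose that $d^s\le n\le d^{s+1}$, and set
\[
R_*=\min\big(R_s(1),R_{s+1}(1)\big).
\]
Both $t=s$ and $t=s+1$ are allowed in \eqref{eq:standing}, so our upper bounds hold with $R_t\le R_*\,\mathrm{polylog}\,n$. Let $P_0$ be the law of a standard Gaussian matrix $Y\in\R^{n\times d}$. It is the instance of \eqref{eq:model} with $x=0$, $\Sigma=I$ and no gross errors.

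\begin{theorem}\label{teo:lower}
There are a constant $c_s>0$ and a numerical constant $\sigma_0$ with the following property. Let $\sqrt n\le k\le n/10$, $D\ge1$, $0<\theta\le1$, and
\[
2\le R\le c_s\,\theta\,D^{-1/4}R_* .
\]
Then there is a mixture $P_1$ of instances of \eqref{eq:model}, with $\sigma_0$-subgaussian small errors and a random number of gross errors, such that:
\begin{enumerate}
\item every instance has $\|x\|\ge\eta R/3$ and $\|\Sigma-I\|\ge\eta R^2/3$;
\item with probability at least $1-2e^{-k/16}$, there are at most $k$ gross errors and $b_k(Y)^2\ge kR^2/4$;
\item every polynomial $f(Y)$ of degree at most $D$ obeys
\[
|\E_{P_1}f-\E_{P_0}f|\le\theta\,\sqrt{\operatorname{Var}_{P_0}f}.
\]
\end{enumerate}
\end{theorem}

An estimate of the mean with error below $\eta R/6$ would distinguish $P_1$ from $P_0$. So would an estimate of the covariance with error below $\eta R^2/6$, or a certificate that $b_k^2<kR^2/4$ for Gaussian matrices. Taking $D$ and $1/\theta$ to be powers of $\log n$, we see that polynomials of polylogarithmic degree cannot make this distinction when $R=R_*/\mathrm{polylog}\,n$.

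An error of order $\sqrt{d/n}+\eta$ is unavoidable for any estimator \cite{CGR}. This accounts for the first term in our rates, and for the case in which $R_*$ is too small for the theorem to apply. Within the low-degree framework, then, the best rates for the mean and the covariance are
\[
\sqrt{d/n}+\eta R_*\qquad\text{and}\qquad\sqrt{d/n}+\eta R_*^2,
\]
up to logarithmic factors.

\section{Proofs}\label{sec:proofs}

We first collect some known inequalities. We then analyze the decoder, bound the norm of the small errors, and prove the lower bound.

\subsection{Preliminaries}

\begin{lemma}\label{lem:facts}
The following hold with a numerical constant $C$.
\begin{enumerate}
\item[(a)] \emph{(Talagrand; see \cite[Theorems 8.5.5 and 8.6.1]{Ver}.)} Let $Z$ be a $\sigma$-subgaussian vector, $G$ a standard Gaussian vector of the same dimension, and $\mathcal M$ a subset of the Euclidean unit ball containing $0$. For $a>0$, with probability at least $1-2e^{-a^2}$,
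\[
\sup_{M\in\mathcal M}\ip MZ\le C\sigma\Big(\E\sup_{M\in\mathcal M}\ip MG+a\Big).
\]
\item[(b)] \emph{(See \cite[Theorem 5.1]{Tropp}.)} Independent positive semidefinite $m\times m$ matrices $X_i$ obey
\[
\E\Big\|\sum_iX_i\Big\|\le2\Big\|\sum_i\E X_i\Big\|+C\log(2m)\,\E\max_i\|X_i\| .
\]
\item[(c)] \emph{(See \cite[Section 3.2]{dlPG}.)} If $f$ is a polynomial of degree at most $q$ in independent Gaussian variables, with coefficients in a normed space, then $(\E\|f\|^r)^{1/r}\le C_q\,r^{q/2}\,\E\|f\|$ for all $r\ge1$, where $C_q$ depends only on $q$.
\end{enumerate}
\end{lemma}

We use only two properties of a pseudo-expectation. If $f$ and $g$ are vectors of polynomials of degree at most $2t$, and $Q$ is a symmetric matrix, then
\begin{equation}\label{eq:rules}
\big(\pE\ip fg\big)^2\le\pE\|f\|^2\,\pE\|g\|^2,\qquad\pE\ip f{Qf}\le\|Q\|\,\pE\|f\|^2 .
\end{equation}
Both follow from the positivity of $\pE$ on squares. Identities that hold on $\mathcal X$, such as $w_i^2=w_i$, may be used freely.

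\subsection{The decoder}

\subsubsection{Proof of Theorem \ref{teo:mean}}

Let $E$ be the set of gross errors. For $s=\mathbf 1_E$, the $i$th row of $H_\tau(s)$ is either $0$ or $z_i-z_{i+\tau}$. By \eqref{eq:props} and the triangle inequality, this $s$ is feasible. Hence $\|\hat s\|_{\ell_1}\le k$ and $n-|K|\le4k$. Split $K$ into $J=K\setminus E$ and $I=K\cap E$. Then
\[
|I|\le k,\qquad|J^c|\le5k,\qquad|J|\ge n/2,\qquad|K|\ge3n/5 .
\]

We first record some consequences of $b_k(Z)\le\lambda$. Over any set of at most $k$ indices, the sum of the $z_i$ has norm at most $\sqrt k\lambda$, and the sum of the $z_iz_i^*$ has norm at most $\lambda^2$. Splitting $J^c$ into five such sets gives
\begin{equation}\label{eq:removed}
\Big\|\sum_{i\in J^c}z_i\Big\|\le5\sqrt k\lambda,\qquad\Big\|\sum_{i\in J^c}z_iz_i^*\Big\|\le5\lambda^2 .
\end{equation}
Let $\bar z_J$ be the average of the $z_i$ over $J$, and let $S=\frac1n\sum_iz_iz_i^*$. An average over at least $k$ indices is an average of averages over exactly $k$ indices, so
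\begin{equation}\label{eq:avg}
\|\bar z\|\le\lambda/\sqrt k,\qquad\|\bar z_J\|\le\lambda/\sqrt k,\qquad\|S\|\le\lambda^2/k .
\end{equation}

Next we bound the gross errors that were kept. Fix a unit vector $v$. When $i$ and $i+\tau$ both lie in $K$, the $i$th row of $H_\tau(\hat s)$ has weight at least $1/2$. Since $b_k(H_\tau(\hat s))\le2\lambda$,
\[
\sum_{i\in I:\ i+\tau\in J}\ip{y_i-y_{i+\tau}}{v}^2\le16\lambda^2 .
\]
Summing over $\tau$ gives $\sum_{i\in I}\sum_{j\in J}\ip{y_i-y_j}v^2\le16n\lambda^2$. Put $r_i=y_i-x$, so that $r_j=z_j$ on $J$. Jensen's inequality in $j$ yields $\sum_{i\in I}\ip{r_i-\bar z_J}v^2\le32\lambda^2$. Together with \eqref{eq:avg}, this gives
\begin{equation}\label{eq:kept}
\Big(\sum_{i\in I}\ip{r_i}v^2\Big)^{1/2}\le(\sqrt{32}+1)\lambda\le7\lambda .
\end{equation}

Finally,
\[
h:=\hat x-x^{\Id}=\frac1{|K|}\Big((n-|K|)\,\bar z-\sum_{i\in J^c}z_i+\sum_{i\in I}r_i\Big).
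\]
By \eqref{eq:removed}--\eqref{eq:kept}, $\|h\|\le(4+5+7)\sqrt k\lambda/|K|\le27\sqrt k\lambda/n$, which proves the theorem.

\subsubsection{Proof of Theorem \ref{teo:cov}}

With the same notation,
\[
\hat\Sigma-\Sigma^{\Id}=\frac1{|K|}\Big((n-|K|)S-\sum_{i\in J^c}z_iz_i^*+\sum_{i\in I}r_ir_i^*\Big)-\big(\bar zh^*+h\bar z^*+hh^*\big).
\]
The first term has norm at most $(4+5+49)\lambda^2/|K|\le97\lambda^2/n$. The second has norm at most $54\lambda^2/n+729k\lambda^2/n^2\le127\lambda^2/n$. This proves \eqref{eq:cov}.

\subsubsection{Proof of Corollaries \ref{cor:mean} and \ref{cor:cov}}

For $n\ge d$, the standard bounds $\|\bar z\|\le C\sigma\sqrt{d/n}$ and $\|\Sigma^{\Id}-\Sigma\|\le C\sigma^2\sqrt{d/n}$ hold with probability $1-O(e^{-d})$; see \cite[Chapter 4]{Ver}. Substituting \eqref{eq:lambda} into \eqref{eq:mean} and \eqref{eq:cov} gives Corollary \ref{cor:mean} and the first part of Corollary \ref{cor:cov}.

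For the second part, let $Z'=Z\Sigma^{-1/2}$, and work on the event that $Z'$ obeys \eqref{eq:lambda} and the standard bounds above. Suppose we hold a matrix $U\succeq\Sigma$, possibly computed from the data. The small errors of the samples $U^{-1/2}y_i$ are the rows of $Z'B$, where $B=\Sigma^{1/2}U^{-1/2}$ has norm at most $1$. Multiplication by $B$ increases neither $N$, by \eqref{eq:props}, nor the error of the ideal covariance. Applying Theorem \ref{teo:cov} and undoing the whitening, we obtain $\hat\Sigma$ with
\[
-\varepsilon U\preceq\hat\Sigma-\Sigma\preceq\varepsilon U .
\]
Then $U'=\hat\Sigma+\varepsilon U$ obeys $\Sigma\preceq U'\preceq\Sigma+U/2$. Starting from $U=\kappa I$, we have $U\preceq(2+2^{-j}\kappa)\Sigma$ after $j$ such updates. Thus $U\preceq3\Sigma$ for $j=\lceil\log_2\kappa\rceil$, and one more call gives the claim.

\subsection{The norm of the small errors}

In this subsection and in the Appendix, $C$ is a constant depending only on $t$, and $L$ is a quantity of the form $(\log n)^C$. Both may change from line to line. For a nonnegative random variable $X$, we write $X\prec a$ if $(\E X^r)^{1/r}\le a(\log n)^{C(t,r)}$ for each fixed $r\ge1$. Such bounds may be multiplied, by H\"older's inequality. Lemma \ref{lem:facts}(c), applied with an exponent of order $\log n$, gives
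\begin{equation}\label{eq:max}
\max_i\|f_i\|\prec\max_i\E\|f_i\|
\end{equation}
for any family of at most $n^2$ Gaussian polynomials of degree $O(t)$.

Let $t\ge2$, and let $\xi_i^1,\dots,\xi_i^t$, $1\le i\le n$, be independent standard Gaussian vectors in $\R^d$. Put
\[
a_i=\xi_i^1\otimes\dots\otimes\xi_i^{t-1},\qquad\zeta_i=\xi_i^t,\qquad T_i=a_i\otimes\zeta_i .
\]
Let $\Phi$ be the $n\times d^t$ matrix with rows $T_i$. Let $A$ and $B$ be the Gram matrices of $(a_i)$ and $(\zeta_i)$ \emph{with their diagonals set to zero}. The vectors $T_i$ are isotropic, so Lemma \ref{lem:facts}(b) and \eqref{eq:max} give
\begin{equation}\label{eq:Phi}
\E\|\Phi\|^2\le2n+Ld^t .
\end{equation}
The same tools, together with $d^{t-1}\le n$, give
\begin{equation}\label{eq:four}
\begin{aligned}
\alpha&:=\max_i\|a_i\|^2\prec d^{t-1},&\qquad\beta&:=\max_i\|\zeta_i\|^2\prec d,\\
\gamma&:=\max_{i,j}B_{ij}^2\prec d,&\mu&:=\Big\|\sum_ia_ia_i^*\Big\|\prec n .
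\end{aligned}
\end{equation}
The usual chi-squared tail bound also gives $\E\beta\le C(d+\log n)$. The improvement over \eqref{eq:old} comes from the next lemma, which is proved in the Appendix.

\begin{lemma}\label{lem:W}
Suppose $n\le d^t$. The symmetric $n^2\times n^2$ matrix
\[
W_{(x,y),(x',y')}=B_{xx'}\,B_{yy'}\,A_{xy'}\,A_{yx'},\qquad1\le x,y,x',y'\le n,
\]
obeys $\E\|W\|\le L\,nd^t$.
\end{lemma}

\subsubsection{Proof of Theorem \ref{teo:noise}}

\paragraph{Reduction to Gaussian rows.}
Put
\[
V(Z)=\max_{\pE}\ \pE\sum_iw_i\ip{z_i}v^2 .
\]
By \eqref{eq:rules} and the identity $1-w_i=(1-w_i)^2$, we have $N(Z)^2\le V(Z)\le\|Z\|^2$. In particular, $N$ is the support function of a symmetric convex subset of the Frobenius unit ball. Independence of the rows makes $Z$ a $\sigma$-subgaussian vector in $\R^{nd}$. Let $G$ be a standard Gaussian matrix with rows $g_i$. By Lemma \ref{lem:facts}(a) with $a=\sqrt d$, it suffices to prove that
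\begin{equation}\label{eq:goal}
\E V(G)\le C\left[d+k\Big(\frac{n+L\sqrt{nd^t}}{k}\Big)^{1/t}\right],
\end{equation}
since the right-hand side is at most $C(d+kR_t(L^2)^2)$. This way of passing from Gaussian to subgaussian data is due to \cite{DHPT1}. For $t=1$, \eqref{eq:goal} follows from $\E\|G\|^2\le Cn$, so we assume $t\ge2$.

\paragraph{Passing to a Hermite polynomial.}
Given $\pE$, we define which vectors $c=(c_1,\dots,c_n)$ of polynomials are \emph{admissible}. For even $t$, the only admissible vector is $c_i=w_i/\sqrt k$. For odd $t$, we allow $c_i=w_if_i(v)$ with any linear forms $f_i$ such that $k\,\pE\sum_ic_i^4\le1$. In both cases we have, on $\mathcal X$,
\[
k\sum_ic_i^4-\|c\|^4=\frac12\sum_{i,j}(w_jc_i^2-w_ic_j^2)^2 .
\]
Hence every admissible $c$ obeys
\begin{equation}\label{eq:adm}
\pE\|c\|^4\le k\,\pE\sum_ic_i^4\le1 .
\end{equation}
For a family $X=(X_1,\dots,X_n)$ of tensors of order $t$, set
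\[
\Psi(X)=\sup_{\pE,\ c\text{ admissible}}\Big|\pE\sum_ic_i\ip{X_i}{v^{\otimes t}}\Big| .
\]
This is a deterministic seminorm. By \eqref{eq:rules} and \eqref{eq:adm}, it is at most the operator norm of the matrix with rows $X_i$.

Realize $g_i$ as $t^{-1/2}\sum_l\xi_i^l$ and put $X_i=t^{t/2}\,\E[T_i\mid G]$. Let $\He_t$ be the monic Hermite polynomial. For every unit vector $v$,
\begin{equation}\label{eq:hermite}
\ip{X_i}{v^{\otimes t}}=\He_t(\ip{g_i}v).
\end{equation}
To see this, let $x_l=\ip{\xi_i^l}v$ and $x=\ip{g_i}v=t^{-1/2}\sum_lx_l$. The rest of $G$ is independent of the $x_l$, so the left-hand side is $t^{t/2}\E[x_1\cdots x_t\mid x]$. For every real $\omega$, both this function and $\He_t(x)$ have inner product $\omega^t$ with $e^{\omega x-\omega^2/2}$, so they are equal.

Now fix $G$ and $\pE$. For a polynomial $\varphi$ in one variable, put
\[
\nu(\varphi)=\frac1k\,\pE\sum_iw_i\,\varphi(\ip{g_i}v).
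\]
Then $\nu(1)=1$. A nonnegative polynomial in one variable is a sum of squares, so $\nu(\varphi)\ge0$ if $\varphi\ge0$ and $\deg\varphi\le4t-2$. Choose $j\in\{0,1\}$ so that $r=t+j$ is even, and define $\rho\ge1$ by $\rho^r=1+\nu(x^r)$. For even $q\le r$, the inequality $(x/\rho)^q\le1+(x/\rho)^r$ gives $\nu(x^q)\le2\rho^q$.

When $t$ is odd we have $r\ge4$, so $c_i=w_i\ip{g_i}v/(2\rho\sqrt k)$ is admissible. For either parity, \eqref{eq:hermite} then yields
\[
\nu(x^j\He_t)\le2\rho^j\,\Psi(X)/\sqrt k .
\]
Since $x^r\le2x^j\He_t(x)+C$ for all real $x$, we conclude that $\rho^t\le C(1+\Psi(X)/\sqrt k)$. Moreover $\pE\sum_iw_i\ip{g_i}v^2=k\nu(x^2)\le2k\rho^2$. We maximize over $\pE$ and take expectations. Jensen's inequality gives $\E\Psi(X)^2\le t^t\,\E\Psi(T)^2$, where $T=(T_1,\dots,T_n)$, and therefore
\begin{equation}\label{eq:reduce}
\E V(G)\le Ck\left(1+\frac{\E\Psi(T)^2}{k}\right)^{1/t}.
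\end{equation}
If $n\ge d^t$, then \eqref{eq:goal} follows from $\Psi(T)\le\|\Phi\|$ and \eqref{eq:Phi}. We assume from now on that $n<d^t$.

\paragraph{Separating the diagonal.}
Fix $\pE$ and an admissible $c$. Write $p=v^{\otimes(t-1)}$, which is a unit vector on $\mathcal X$. By \eqref{eq:rules},
\begin{equation}\label{eq:split}
\begin{aligned}
\Big(\pE\sum_ic_i\ip{T_i}{v^{\otimes t}}\Big)^2&\le\pE\Big\|\sum_ic_i\ip{a_i}p\,\zeta_i\Big\|^2\\
&\le\beta\,\pE\sum_ic_i^2\ip{a_i}p^2+\pE\ip Q{pp^*},
\end{aligned}
\end{equation}
where $Q=\sum_{i,j}c_ic_jB_{ij}\,a_ia_j^*$. We bound the two terms in different ways.

\paragraph{The off-diagonal term.}
By \eqref{eq:rules}, $\pE\ip Q{pp^*}\le(\pE\|Q\|_F^2)^{1/2}$. Expand
\[
\|Q\|_F^2=\sum_{i,j,i',j'}c_ic_jc_{i'}c_{j'}\,B_{ij}B_{i'j'}\ip{a_i}{a_{i'}}\ip{a_j}{a_{j'}} .
\]
The terms with $i\ne i'$ and $j\ne j'$ add up to $\ip{c\otimes c}{W(c\otimes c)}$, with $(i,j')$ as the row index and $(j,i')$ as the column index. Inclusion--exclusion on the remaining terms gives
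\[
\|Q\|_F^2=\ip{c\otimes c}{W(c\otimes c)}+2\sum_i\|a_i\|^2\Big\|\sum_jc_ic_jB_{ij}a_j\Big\|^2-\sum_{i,j}\|a_i\|^2\|a_j\|^2(c_ic_jB_{ij})^2 .
\]
The last sum is a sum of squares. For the middle one, \eqref{eq:rules} gives
\[
\pE\Big\|\sum_jc_ic_jB_{ij}a_j\Big\|^2\le\mu\gamma\,\pE\,c_i^2\|c\|^2 .
\]
These steps are legitimate because $\deg(c_ic_j)\le4\le2t$. By \eqref{eq:adm},
\[
\pE\|Q\|_F^2\le\Gamma:=\|W\|+2\alpha\mu\gamma .
\]
The variable $\Gamma$ depends on neither $\pE$ nor $c$. By Lemma \ref{lem:W} and \eqref{eq:four},
\begin{equation}\label{eq:Gamma}
\E\sqrt\Gamma\le L\sqrt{nd^t}.
\end{equation}

\paragraph{The diagonal term for $t\ge3$.}
Apply the second rule in \eqref{eq:rules} to the vector $\ip{a_i}p\,p$ and the matrix $a_ia_i^*$. This gives $\pE\ip{a_i}p^4\le\alpha\,\pE\ip{a_i}p^2$, and hence $\pE\sum_i\ip{a_i}p^4\le\alpha\mu$. By Cauchy--Schwarz and \eqref{eq:adm},
\[
\beta\,\pE\sum_ic_i^2\ip{a_i}p^2\le\beta\sqrt{\alpha\mu/k}\prec\sqrt{nd^t}\,\sqrt{d/k}.
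\]
Here $k\ge\sqrt n\ge d$ by \eqref{eq:standing}. Thus \eqref{eq:split} and \eqref{eq:Gamma} give $\E\Psi(T)^2\le L\sqrt{nd^t}$, and \eqref{eq:goal} follows from \eqref{eq:reduce}.

\paragraph{The diagonal term for $t=2$.}
Now $k$ may be smaller than $d$, but the diagonal term has the same form as the quantity we are estimating. Indeed $c_i^2=w_i/k$, $p=v$, and the $a_i$ are the rows of a standard Gaussian matrix $G'$ independent of $\beta$. The diagonal term is therefore at most $\beta V(G')/k$, and
\[
\E\Psi(T)^2\le C(d+\log n)\,\frac{\E V(G)}{k}+L\sqrt{nd^2}.
\]
Inserting this into \eqref{eq:reduce} and squaring, we find
\[
(\E V(G))^2\le C\left(k^2+(d+\log n)\,\E V(G)+kL\sqrt{nd^2}\right).
\]
Since $\E V(G)$ is finite and $\log n\le k$, this gives $\E V(G)\le C(d+k+(kL\sqrt{nd^2})^{1/2})$. This implies \eqref{eq:goal} and completes the proof.

\subsection{The lower bound}

We hide a moment-matching distribution in a random direction. The polynomial correction used to match moments comes from \cite{DKS}, and the low-degree computation follows \cite{MW}.

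\subsubsection{Proof of Theorem \ref{teo:lower}}

Let $\phi$ be the standard normal density. Let $F_1$ put mass $\omega=1/(1+2^{2s+1})\le1/9$ at $2R$ and mass $1-\omega$ at $-R$. Its mean is at most $-2R/3$, its second moment is at least $R^2$, and its moment of order $2s+1$ is zero. Let $q$ be the function supported on $[-1,1]$, and equal there to a polynomial of degree at most $2s+1$, which is determined by
\[
\int x^jq(x)\,dx=\frac\eta2\Big(\int x^j\phi(x)\,dx-\int x^j\,dF_1\Big),\qquad0\le j\le2s+1 .
\]
The right-hand side vanishes for $j=0$ and $j=2s+1$. For the other $j$ it is at most $C_s\eta R^{2s}$ in absolute value. Hence $\sup|q|\le C_s\eta R^{2s}$, with a new constant $C_s$.

Since $d^s\le n$, we have $\eta R^{2s}\le c_s^{2s}\eta R_s(1)^{2s}\le2c_s^{2s}$. For $c_s$ small enough, it follows that
\[
F_0=\phi+q/(1-\eta/2)
\]
is a probability density bounded by $2\phi$. After centering, it is subgaussian with a numerical constant. Its mean is at least $\eta R/3$. Because $R\ge2$, its variance is at most $1-\frac\eta2(R^2-1)\le1-\eta R^2/3$. The mixture $F=(1-\eta/2)F_0+(\eta/2)F_1$ has the same moments as $\phi$ up to order $2s+1$.

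To define $P_1$, draw a uniformly random unit vector $u\in\R^d$. Draw $n$ independent samples whose component along $u$ has law $F_0$, with an independent standard Gaussian component on $u^\perp$. Then, for each sample independently with probability $\eta/2$, replace its component along $u$ by a draw from $F_1$. The first claim follows from the properties of $F_0$. By Chernoff's bound, the number of replacements lies in $[k/4,k]$ with probability at least $1-2e^{-k/16}$. Each replaced sample has $|\ip{y_i}u|\ge R$, which gives the second claim.

For the third, let $h_j=\He_j/\sqrt{j!}$ and $m_j=\int h_j\,dF$. Then $m_0=1$ and $m_1=\dots=m_{2s+1}=0$. The formula $\He_j(x)=\E(x+\mathrm ig)^j$, with $g$ standard normal, gives $|\He_j(x)|\le(|x|+\sqrt j)^j$, and so $|h_j(x)|\le(2+2|x|)^j$. For $j\ge2s+2$, therefore,
\begin{equation}\label{eq:mj}
|m_j|\le\frac\eta2(5R)^j+2\cdot4^j\sup|q|\le C_s\,\eta\,(5R)^j .
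\end{equation}

Condition on $u$ and expand in a Hermite basis adapted to $u$. On polynomials of degree at most $D$, the functional $f\mapsto\E_{P_1}[f\mid u]$ is represented in $L^2(P_0)$ by
\[
\ell_u=\sum_{j_1+\dots+j_n\le D}\ \prod_im_{j_i}h_{j_i}(\ip{y_i}u).
\]
Put $\ell=\E_u\ell_u$. By Cauchy--Schwarz, it suffices to show that $\E_{P_0}\ell^2\le1+\theta^2$. Let $u'$ be an independent copy of $u$. For a standard Gaussian vector $y$, we have $\E_y\,h_j(\ip yu)h_l(\ip y{u'})=\delta_{jl}\ip u{u'}^j$. Also $0\le\E\ip u{u'}^j\le(D/d)^{j/2}$ for $j\le D$. Hence
\[
\E_{P_0}\ell^2=\sum_{j_1+\dots+j_n\le D}\E\ip u{u'}^{j_1+\dots+j_n}\prod_im_{j_i}^2\le\exp\Big(n\sum_{j\ge2s+2}m_j^2(D/d)^{j/2}\Big).
\]
Set $\chi=25R^2\sqrt{D/d}$. From $R\le c_s\theta D^{-1/4}R_{s+1}(1)$ and $n\le d^{s+1}$, we obtain
\[
\eta^2n\,\chi^{2s+2}\le2(5c_s\theta)^{4s+4}.
\]
Since $\eta^2n\ge1$, this forces $\chi\le1/2$ for small $c_s$. By \eqref{eq:mj}, the exponent above is then at most $2C_s^2\eta^2n\chi^{2s+2}$, which is at most $\theta^2/2$ for small $c_s$. As $e^{\theta^2/2}\le1+\theta^2$, the theorem follows.

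\section{Discussion}

We have given one convex program which estimates both the mean and the covariance of a subgaussian distribution from corrupted samples, at rates that match a low-degree lower bound at every polynomial sample size. The plan of the decoder and the comparison with the ideal estimate come from \cite{CR}. Soft outlier weights and pairwise differences are familiar in robust statistics \cite{DKKLMS}, and the control of small subsets in \eqref{eq:removed} is a form of the resilience of \cite{SCV}. Fourth-moment certificates go back to \cite{BBHKSZ}; see \cite{HT} for recent worst-case results. The idea of eliminating the direction $v$ through a Schatten norm, and bounding the resulting polynomial in $w$, is from \cite{DHPT2}. What we add is the passage to a decoupled Hermite tensor of any order, the separate treatment of the diagonal in \eqref{eq:split}, and the comparison argument behind Lemma \ref{lem:W}.

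The results have limits. Theorem \ref{teo:lower} is a statement about polynomials, and is not a proof of hardness for all polynomial-time algorithms. Low-degree predictions are known to fail for some other problems \cite{JV}. The theorem also uses the freedom to vary the moments of the small errors. It does not apply when they are known to be exactly Gaussian, where better rates are available \cite{DKKLMS}. Our gain over \eqref{eq:old} is a power of $\eta$ in the sample size, so nothing is gained when $\eta$ is a constant.

Finally, we have not tried to optimize the logarithmic factors, and the semidefinite programs are too large to be practical. It would be useful to know whether a spectral method can achieve the same rates.

\section{Appendix: Proof of Lemma \ref{lem:W}}

For $1\le l\le t$, let $F^l$ be the Gram matrix of $(\xi_i^l)_i$ with its diagonal set to zero. These matrices are independent and identically distributed. Writing $\circ$ for the entrywise product, we have $A=F^1\circ\dots\circ F^{t-1}$ and $B=F^t$. The matrix $\Theta=A\circ B$ is the off-diagonal part of $\Phi\Phi^*$. We first show that for every integer $m\ge1$,
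\begin{equation}\label{eq:compare}
\E\tr W^{2m}\le\E\big(\tr\Theta^{2m}\big)^2 .
\end{equation}

Let $z=(x_r,y_r)_r$ range over the sequences of pairs of indices, with $r$ taken modulo $2m$. Put
\[
\pi(z)=\E\prod_rF^1_{x_rx_{r+1}}F^1_{y_ry_{r+1}} .
\]
We have $\pi(z)\ge0$, because the product is a polynomial with nonnegative coefficients in independent centered Gaussian variables. Let $z^\dagger$ be obtained from $z$ by exchanging $x_r$ and $y_r$ for every odd $r$. This is well defined since $2m$ is even, and $z\mapsto z^\dagger$ is a bijection. For each $r$, it replaces the two edges $x_rx_{r+1}$ and $y_ry_{r+1}$ by the two edges $x_ry_{r+1}$ and $y_rx_{r+1}$. By independence,
\[
\E\tr W^{2m}=\sum_z\E\prod_rB_{x_rx_{r+1}}B_{y_ry_{r+1}}A_{x_ry_{r+1}}A_{y_rx_{r+1}}=\sum_z\pi(z)\,\pi(z^\dagger)^{t-1}.
\]
H\"older's inequality bounds the last sum by $\sum_z\pi(z)^t$. By independence again,
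\[
\sum_z\pi(z)^t=\E\sum_z\prod_r\Theta_{x_rx_{r+1}}\Theta_{y_ry_{r+1}}=\E\big(\tr\Theta^{2m}\big)^2,
\]
which proves \eqref{eq:compare}.

Take $m=\lceil\log n\rceil$. Since $\Theta$ is a Gaussian polynomial of degree $2t$, \eqref{eq:compare} and Lemma \ref{lem:facts}(c) give
\[
\E\|W\|\le\big(n^2\,\E\|\Theta\|^{4m}\big)^{1/(2m)}\le L\,(\E\|\Theta\|)^2 .
\]

It remains to estimate $\E\|\Theta\|$. Let $I$ be a uniformly random set of indices. Each off-diagonal position lies in $I\times I^c$ with probability $1/4$, so $\|\Theta\|\le4\,\E_I\|\Theta_{I\times I^c}\|$. For fixed $I$, this block is distributed as a submatrix of $\Phi\Phi'^*$, where $\Phi'$ is an independent copy of $\Phi$ with rows $T'_j$. Hence
\[
(\E\|\Theta\|)^2\le16\,\E\|\Phi\Phi'^*\|^2=16\,\E\Big\|\sum_j(\Phi T'_j)(\Phi T'_j)^*\Big\| .
\]
Given $\Phi$, the summands are independent and each has mean $\Phi\Phi^*$. Also $\E\|\Phi T'_j\|^2=nd^t$. Lemma \ref{lem:facts}(b), \eqref{eq:max} and \eqref{eq:Phi} now yield
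\[
\E\|\Phi\Phi'^*\|^2\le2n\,\E\|\Phi\|^2+L\,nd^t\le4n^2+L\,nd^t .
\]
Since $n\le d^t$, this is at most $L\,nd^t$, and the lemma follows.

\end{document}
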